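\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\BM}{\mathsf B}

\title{\textbf{Constant density and wave selection in a\\ stochastic model for self-organized growth}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Hannezo et al.\ observed in simulations that randomly branching tips, which stop when they meet the structure already built, produce a static tissue of constant density behind a thin layer of growth. Rigorous work on their model has concerned the traveling waves of its one-dimensional mean-field equation. We prove the observation for a lattice version of the particle system itself, in every dimension $d\ge2$ and over an infinite time horizon. Let $K$ be the carrying capacity of a site of a fine lattice. With probability tending to one as $K\to\infty$, a single active particle generates a tissue that grows forever. Its density differs from the universal value $2$ by $o(1)$ in the mean, and all but a fraction $o(1)$ of it is built by the passage of the critical wave found by Kreten. Its radius grows at speed $2-(\pi^2+o(1))/\log^2K$. In dimension one, the process dies out almost surely. The system is not monotone. We replace monotonicity by a pathwise inequality for the occupation time and by a contraction in a weighted Hellinger distance.

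\medskip
\noindent\textbf{Key words}: Branching morphogenesis, interacting particle system, traveling wave, self-organization, Brunet--Derrida correction.\\
\textbf{MSC2020}: 60K35, 92C15, 35C07, 35K57.
\end{abstract}

\section{Motivation and result}

The ducts of the mammary gland and of the kidney are laid down by tips that move, split and eventually stop. Hannezo \textit{et al.}\ \cite{Han} proposed that a tip needs no global guidance for this: it explores space at random and stops when it comes close to the existing structure. In their simulations in two and three dimensions, this rule organizes the whole tissue. The network expands at a constant speed, its active tips form a thin outer layer, and its interior is frozen at a constant density. They explained these findings by the mean-field system
\begin{equation}\label{PDE}
A_t=\Delta A+A-A(A+I),\qquad I_t=A(A+I)+rA
\end{equation}
for the densities $A$ of \textit{active} and $I$ of \textit{inactive} particles.

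Kreten \cite{K1} classified the traveling waves of \eqref{PDE} on the line. We use the following case of his Theorem 1.1. Up to translation, the system
\begin{equation}\label{wave}
0=a''+2a'+a-a(a+i),\qquad 0=2i'+a(a+i)+ra
\end{equation}
has exactly one bounded, non-negative and non-constant solution with $i(+\infty)=0$. It satisfies $a(\pm\infty)=0$ and $i(-\infty)=2$, for every $r\geq0$. We fix one translate $(a,i)$ and call it the \textit{critical wave}. In \cite{K2}, Kreten added a diffusion to the inactive particles and proved local stability of the resulting critical wave, under a spectral assumption that he checked numerically.

The biological claim, however, is about the random process. Every state $A=0$, $I=\mathrm{const}$ is stationary, and inactive particles are never removed. So the noise leaves a permanent record, and no restoring force brings the density back to $2$. A law of large numbers on bounded time intervals, as in \cite{AT} or, for related networks, in \cite{CDR,Kuw}, does not say what happens while the tissue becomes arbitrarily large. The goal of this paper is to answer that question.

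\begin{definition}[The growth process]
Let $r>0$, $K\ge1$ and $\eps\in(0,1]$. Particles live on $\eps\Z^d$, and inactive particles never move or change. Each active particle
\begin{itemize}[itemsep=0pt]
\item jumps to each of the $2d$ neighboring sites at rate $\eps^{-2}$,
\item splits into two active particles at rate $1$,
\item produces an inactive particle at its site at rate $r$,
\item becomes inactive at rate $n/K$, where $n$ is the number of other particles, of either type, at its site.
\end{itemize}
The process starts from one active particle at the origin. We write $KA(t,x)$ and $KI(t,x)$ for the numbers of active and inactive particles at the site nearest to $x\in\R^d$.
\end{definition}

These rates correspond term by term to \eqref{PDE}. We let the mesh $\eps=\eps_K$ depend on $K$ in such a way that
\begin{equation}\label{regime}
\eps\log K\to0,\qquad \frac{\log(1/\eps)}{\log K}\to0\qquad\text{as }K\to\infty .
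\end{equation}
An example is $\eps=(\log K)^{-2}$. The next definition describes a point whose surroundings follow the outgoing critical wave during their entire history.

\begin{definition}\label{def:org}
Let $\sigma>0$. A point $x\ne0$ is \textit{$\sigma$-organized} if there is $t_x\in\R$ such that, for all $t\ge0$ and all $|y-x|\le1/\sigma$,
\[
|A(t,y)-a(z)|+|I(t,y)-i(z)|\le\sigma,\qquad\text{where } z=\frac{x}{|x|}\cdot(y-x)-2(t-t_x).
\]
\end{definition}

\begin{theorem}\label{main}
Let $d\ge2$ and $r>0$, and assume \eqref{regime}. There is $c_0=c_0(d,r)>0$ such that, for every $\sigma\in(0,1)$, the following hold with a probability that tends to $1$ as $K\to\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{Survival.} There are active particles at all times.
\item \textup{Constant density.} The final density $I(\infty,x)=\lim_{t\to\infty}I(t,x)$ satisfies
\[
\limsup_{R\to\infty}\frac1{|B(0,R)|}\int_{B(0,R)}|I(\infty,x)-2|\,dx\le\sigma .
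\]
\item \textup{Wave selection.} For all large $R$ and on every radius of $B(0,R)$, the points that are not $\sigma$-organized have total length at most $\sigma R$.
\item \textup{Speed.} Put $v_\pm=2-(\pi^2\mp\sigma)/\log^2K$. For all large $t$, every site visited up to time $t$ lies in $B(0,v_+t)$, whereas on every ray from the origin the set $\{I(t,\cdot)\ge c_0\}$ has length at least $v_-t$.
\end{enumerate}
\end{theorem}

The order of the limits matters: $R$ and $t$ tend to infinity while $K$ is fixed. Part (iii) makes the thin layer of growth precise. At a typical point, the tissue is built by one passage of the pulse $a$, in a time of order one. The assumption $d\ge2$ cannot be dropped, even though the wave itself is one-dimensional.

\begin{theorem}\label{oned}
Let $d=1$. For all $r>0$, $K\ge1$ and $\eps\in(0,1]$, almost surely no active particle is left after some finite time.
\end{theorem}

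We know of no earlier long-time result for this particle system. Its closest relatives are spatial epidemics. Cox and Durrett \cite{CD} proved a shape theorem for such a model, Zheng and Zhu \cite{ZZ} found the speed and the final size for large villages, and Lalley, Perkins and Zheng \cite{LPZ} proved extinction on the line for a measure-valued version. In the lattice epidemics, the infected set is a percolation cluster that does not depend on the order of events. We know of no such representation here: the chance of a particle to survive depends on when the others have passed, and additional particles can help as well as harm. A planar network with branching and fusion is studied in \cite{BRT}. The correction $\pi^2/\log^2K$ was predicted for one-dimensional fronts by Brunet and Derrida \cite{BD}. Their prediction was proved for monotone models on the line in \cite{BG,MMQ}.

\section{Outline of the paper}

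Section \ref{s:rigid} concerns only the system \eqref{PDE}, and characterizes the critical wave among the solutions defined for all times. Section \ref{s:noise} turns the particle system into a deterministic problem in an independent random environment. We prove local bounds on the spreading in Section \ref{s:local}, join them along rays in Section \ref{s:perc}, and determine the speed in Section \ref{s:speed}. The proof of Theorem \ref{main} is completed in Section \ref{s:end}, and Theorem \ref{oned} is proved in Section \ref{s:oned}.

\subsection{From the particles to the wave}

We drive every site by its own Poisson clocks \cite[Chapter 6]{EK}. A point is called regular if the clocks around it obey the law of large numbers uniformly over their whole lifetime. Near a regular point, the occupation time $U=\int_0^tA$ is a supersolution of an FKPP-equation with a tiny loss term. Integration in time is a classical device for deterministic epidemics \cite{Aro}. Here it gives only an inequality, but one that holds pathwise and for all times. For $d\ge2$, the tissue can grow around the irregular regions.

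Let $\tau(x)$ be the time at which the tissue reaches $x$. Over a distance $\ell$, the inequality for $U$ shows that $\tau$ increases by at most $\ell/2+C\log\ell$. Since the overall speed is at most $2$, this bound must be nearly attained at most points of a ray. Similar averaging arguments are used in first-passage percolation \cite{Hof}. Seen from such a point, the process is close to a solution of \eqref{PDE} that is small ahead of a plane moving with speed $2$.

\subsection{Identifying the wave}

It remains to show that such a solution is the critical wave. We prove that \eqref{PDE} contracts a Hellinger distance with an exponential weight, and we apply this to the solution and its own translates. No spectral information is needed. Weighted relative entropies have been used for scalar fronts in \cite{AHR}, and moving Dirichlet boundaries in \cite{HNRR}.

\medskip
\noindent\textbf{Notation}: We write $\rho=A+I$ and $L=\log K$. The heat kernel of $\partial_t-\Delta$ is $G_t$, and $\BM$ is Brownian motion with generator $\Delta$. Constants $c,C>0$ may change from line to line. In Section \ref{s:rigid} they depend on the solution. In Sections \ref{s:noise}--\ref{s:end} they depend only on $d$ and $r$, unless a subscript says otherwise.

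\section{Rigidity of the critical wave}\label{s:rigid}

\begin{theorem}\label{rigid}
Let $d\geq1$, $r>0$ and $|e|=1$. Let $(A,I)$ be a bounded classical solution of \eqref{PDE} on $\R\times\R^d$ with $0<A\le1$, $I\ge0$ and
\begin{equation}\label{ahead}
A+I\le C\exp\big(-c\,(e\cdot x-2t)+C\log^3(2+|x|)\big).
\end{equation}
Then $(A,I)(t,x)=(a,i)(e\cdot x-2t+z_0)$ for some $z_0\in\R$.
\end{theorem}

In this section we use the moving frame $X=x-2te=(z,y)$, where $z=e\cdot X$ and $y\in\R^{d-1}$. The time derivative at fixed $x$ becomes $\partial_t-2\partial_z$.

\subsection{A contraction}

\begin{lemma}\label{contr}
Let $(A_1,I_1)$ and $(A_2,I_2)$ solve \eqref{PDE}, with $0<A_j\le1$ and $I_j\ge0$. Put $\nu=1$ if $r\ge1$ and $\nu=1/2$ if $r<1$. Then
\[
h=e^z\big(\sqrt{A_1}-\sqrt{A_2}\big)^2,\qquad g=\nu e^z\big(\sqrt{I_1+r}-\sqrt{I_2+r}\big)^2
\]
satisfy
\begin{equation}\label{hg}
\partial_t(h+g)\le\Delta h+2\partial_zg-\tfrac12g .
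\end{equation}
\begin{proof}
Put $J=I+r$, $P=\sqrt A$ and $Q=\sqrt J$. In the variables $(P,Q)$, the reaction terms of \eqref{PDE} form the vector field
\[
F=\Big(\tfrac12P(1+r-P^2-Q^2),\ \frac{P^2(P^2+Q^2)}{2Q}\Big).
\]
We claim that on the convex set $\{0\le P\le1,\ Q\ge\sqrt r\}$, for all $p,q\in\R$,
\begin{equation}\label{jac}
2\,(p,\nu q)\cdot DF\,(p,q)^{\mathsf T}\le p^2+\tfrac32\nu q^2 .
\end{equation}
The right side minus the left side equals
\[
(3A+I)p^2+2PQ\Big(1-\nu-\frac{2\nu A}J\Big)pq+\nu\Big(\frac32-A+\frac{A^2}J\Big)q^2 .
\]
As $A\le1$, this form is non-negative provided that
\[
A\big((1-\nu)J-2\nu A\big)^2\le\nu(3A+I)\big(\tfrac12J+A^2\big).
\]
For $\nu=1$, the left side is $4A^3$ and the right side is at least $3A^3+\frac32AJ$, where $J\ge1$. For $\nu=1/2$, the left side is at most $\frac14AJ(I+r)+A^3\le\frac14IJ+\frac14AJ+A^3$, and the right side is at least $\frac14IJ+\frac34AJ+\frac32A^3$. This proves \eqref{jac}.

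Integrate \eqref{jac} along the segment between $(P_1,Q_1)$ and $(P_2,Q_2)$. The function $(A_1,A_2)\mapsto(\sqrt{A_1}-\sqrt{A_2})^2$ is convex, so the diffusion contributes with the right sign. For $\bar h=e^{-z}h$ and $\bar g=e^{-z}g$, we obtain
\[
(\partial_t-2\partial_z)(\bar h+\bar g)\le\Delta\bar h+\bar h+\tfrac32\bar g.
\]
Multiplication by $e^z$ gives \eqref{hg}.
\end{proof}
\end{lemma}

\subsection{Growth in the weighted frame}

Let $(A,I)$ be as in Theorem \ref{rigid}, and put $w=e^zA$ and $N=2+|t|+|X|$. Then
\begin{equation}\label{weq}
w_t=\Delta w-\rho w,\qquad 0<w\le e^z,\qquad \rho\le C\exp(-cz+C\log^3N).
\end{equation}
In particular, $w(t)\le G_S*w(t-S)$ for all $S>0$. At fixed $x$, $I$ tends to zero as $t\to-\infty$ and has time derivative at most $CA$. Therefore
\begin{equation}\label{Iw}
e^zI(t,z,y)\le C\int_0^\infty e^{-2u}\,w(t-u,z+2u,y)\,du .
\end{equation}

\begin{lemma}\label{quasi}
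It holds that $w+e^zI\le\exp(C\log^4N)$.
\begin{proof}
Consider a point at which $N\le R$, with $R$ large. If $z\le\log^4R$, we use $w\le e^z$. Otherwise $\rho\le z^{-2}$ on $[t-z^2,t+2z^2]\times B(X,3z/4)$. The parabolic Harnack inequality \cite{Lie}, applied at scale $z$, gives $w(t,z,y)\le Cw(t+z^2,z/2,y)$. We repeat this step until $z\le\log^4R$. That takes at most $\log_2R$ steps, and all times involved are $O(R^2)$, so the bound on $\rho$ remains valid. Hence $w\le C^{\log_2R}\exp(\log^4R)$. The bound for $e^zI$ follows from \eqref{Iw}.
\end{proof}
\end{lemma}

Now let $T$ be large, and put $b=\log^5T$ and $s=s(t)=b^2-t$ for $t\le0$. We define
\[
\psi_{\pm}(t,X)=\frac{(z\mp b)_+}{s}\,G_s(z\mp b,y),\qquad m(t)=\int G_s(X)\,w(t,X)\,dX .
\]
The function $\psi_\pm$ solves $\psi_t+\Delta\psi=0$ on $\{z>\pm b\}$ and vanishes on the boundary. For $t\in[-3T,-T/2]$, Lemma \ref{quasi} shows that the region $|X|\ge T^{0.51}$ contributes $O(\exp(-T^{0.01}))$ to the integrals below. We call such terms negligible. For the same $t$ and $|X|\le T^{0.51}$,
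\begin{equation}\label{comp}
c\le G_{s+s'}(X+X')/G_s(X)\le C\qquad\text{if }|X'|\le T^{0.4},\ |s'|\le T^{0.8}.
\end{equation}

\begin{lemma}\label{mass}
For large $T$, it holds that $m(t)\le T^{0.61}$ for all $t\in[-2T,-T/2]$.
\begin{proof}
The boundary term in Green's formula is non-negative, so $\frac d{dt}\int\psi_+w\ge-\int\psi_+\rho w$. Let $t\in[-3T,0]$. For $z\ge b$ and $|X|\le T$, we have $\rho w\le T^{-2}$ by \eqref{weq} and Lemma \ref{quasi}. The region $|X|\ge T$ contributes $O(e^{-cT})$, and $\int\psi_+\le1$. Using Lemma \ref{quasi} again at time $0$, we get
\[
\int\psi_+w\,(t)\le1+\int\psi_+w\,(0)\le\exp(C\log^4b)=T^{o(1)} .
\]

For $t\in[-3T,-T/2]$, we split $m(t)$ into three parts. On $\{z\ge T^{0.4}\}$ we have $G_s\le CT^{0.6}\psi_+$, so this part is at most $T^{0.6+o(1)}$. On $\{z\le0\}$ we have $w\le1$. On the remaining strip we use $w(t)\le G_S*w(t-S)$ with $S=T^{0.9}$. For every $X'$, the function $X\mapsto G_s(X)G_S(X-X')/G_{s+S}(X')$ is a Gaussian density whose variance in $z$ is at least $S$. It gives the strip a mass of at most $T^{0.4}/\sqrt S\le1/2$. Altogether,
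\[
m(t)\le T^{0.6+o(1)}+\tfrac12m(t-S).
\]
Starting from $t\ge-2T$, we can iterate this $\lfloor T^{0.1}\rfloor$ times. The remainder tends to zero, because $m\le\exp(C\log^4T)$ on $[-3T,0]$.
\end{proof}
\end{lemma}

\begin{proof}[\textbf{Proof of Theorem \ref{rigid}}]
We apply Lemma \ref{contr} to $(A_1,I_1)=(A,I)$ and to its translate $(A_2,I_2)(t,z,y)=(A,I)(t+t_1,z,y+y_1)$, where $|t_1|,|y_1|\le1$. Put $w_j=e^zA_j$. Since $I$ is bounded and $r>0$,
\[
h\le|w_1-w_2|,\qquad g\le Ce^z(I_1^2+I_2^2)\le Ce^z(I_1+I_2).
\]
We study $\mathcal E(t)=\int\psi_-(h+g)\,dX$.

\smallskip
\noindent\textbf{Step 1: $\mathcal E$ is almost decreasing.}
By \eqref{hg},
\[
\mathcal E'(t)\le\int_{z=-b}h\,\partial_z\psi_-\,dy+\int g\,\big(\partial_t-2\partial_z-\tfrac12\big)\psi_-\,dX .
\]
The first term is at most $Ce^{-b}s^{-3/2}$, because $h\le2e^z$. With $z'=z+b>0$,
\[
\frac{(\partial_t-2\partial_z-\frac12)\psi_-}{\psi_-}\le\frac{d+2}{2s}+\frac{z'}s-\frac{z'^2}{4s^2}-\frac12 .
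\]
This is bounded above, and it is negative for $z'\le s/4$. The integral of $g\psi_-$ over $\{z'\ge s/4\}$ is $O(e^{-cs})$ by Lemma \ref{quasi}. Since $s\ge b^2$, we obtain $\mathcal E(0)\le\mathcal E(-T)+Ce^{-b}$.

\smallskip
\noindent\textbf{Step 2: $\mathcal E(-T)$ is small.}
Let $t=-T$ and $R=T^{1/3}$. We may restrict to $|X|\le T^{0.51}$, where $\psi_-\le C(z+b)_+T^{-1}G_s$. By Lemma \ref{mass} and \eqref{comp}, the integrals of $G_sw_j$ over this ball are $O(T^{0.61})$. So are those of $G_se^zI_j$: use \eqref{Iw}, in which the range $u\ge R$ is negligible. Hence $\{z\le R\}$ contributes at most $CT^{1/3-1+0.61}$ to $\mathcal E(-T)$.

On $\{z\ge R\}$, the function $g$ is negligible by \eqref{weq} and Lemma \ref{quasi}. Moreover, $\rho\le R^{-2}$ on the cylinder $\mathcal Z=[t-R^2/4,t+1]\times B(X,R/2)$. Interior estimates at scale $R$ \cite{Lie} give
\[
h(t,X)\le|w_1-w_2|\le\frac CR\sup_{\mathcal Z}w\le\frac CR\,\big(G_{2R^2}*w(t-R^2)\big)(X).
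\]
By \eqref{comp} and Lemma \ref{mass}, $\{z\ge R\}$ contributes at most $CT^{0.51-1-1/3+0.61}$. Thus $\mathcal E(-T)\le T^{-0.05}$ for large $T$.

\smallskip
\noindent\textbf{Step 3: conclusion.}
On $B(0,b/2)$ we have $\psi_-(0,\cdot)\ge cb^{-d-1}$. Letting $T\to\infty$ shows that $h=g=0$ at time $0$. The bounds \eqref{weq} are invariant under shifts of $t$, up to the constants, so $h=g=0$ at all times. Hence $(A,I)$ depends only on $z$. It is a bounded solution of \eqref{wave} with $A>0$, and it vanishes at $+\infty$. By Kreten's theorem, it is a translate of $(a,i)$.
\end{proof}

\section{The noise as a random environment}\label{s:noise}

\textbf{Assumption}: In Sections \ref{s:noise}--\ref{s:end}, $A$ and $I$ denote the particle system, extended by zero to $t<0$. We assume \eqref{regime}, so that $L\le1/\eps=K^{o(1)}$, and we take $K$ large. How large may depend on fixed parameters, but never on the realization.

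\medskip
The number of active particles is dominated by a Yule process, so there is no explosion. Put
\[
U(t,x)=\int_0^tA\,ds,\qquad D(t,x)=\int_0^tA\,(\rho-1/K)\,ds\ \ge\ \int_0^tAI\,ds .
\]
We attach to each site $x$ independent Poisson processes of rate one: $\Pi_{x\to y}$ for each neighbor $y$, and $\Pi^1_x,\Pi^2_x,\Pi^3_x$. We construct the process so that the numbers of jumps from $x$ to $y$, of splittings, of produced inactive particles and of inactivations at $x$ up to time $t$ are
\[
\Pi_{x\to y}(K\eps^{-2}U),\qquad \Pi^1_x(KU),\qquad \Pi^2_x(rKU),\qquad \Pi^3_x(KD),
\]
with $U$ and $D$ evaluated at $(t,x)$. Let $\eta=\eps^8$ and
\[
\Lambda_x=1+\max_{\Pi}\,\sup_{u\ge0}\big(|\Pi(u)-u|-\eta u\big),\qquad \Theta(x)=\sup_{y\in\eps\Z^d}\frac{\Lambda_y}{(1+|y-x|)^d},
\]
where the maximum runs over the clocks of $x$. The $\Lambda_x$ are independent and identically distributed. Doob's inequality for the exponential martingales of $\pm\eta\Pi$ gives
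\begin{equation}\label{tail}
\P(\Lambda_x>1+u)\le Ce^{-\eta u}.
\end{equation}

\begin{definition}
A point $x\in\R^d$ is \textit{regular} if $\Theta(x)\le\eps^{-17}$.
\end{definition}

We write $\Delta_\eps f(x)=\eps^{-2}\sum_{y\sim x}(f(y)-f(x))$ and $\lambda_*=K^{-1}\eps^{-17-7d}=K^{-1+o(1)}$. The next result is deterministic.

\begin{proposition}\label{apriori}
At every point, $I(\infty,x)\le C\eps^{-2}(1+\Theta(x))$. If $x_0$ is regular, then at all times and at all sites of $B(x_0,L^6)$,
\begin{gather}
A=\Delta_\eps U+U-D+O(\eps^6),\qquad I=rU+D+O(\eps^6),\label{approx}\\
U\le C,\qquad A\le1+C\eps,\qquad \tfrac r2U-\lambda_*\le I\le CU+C\eps^6,\label{bounds}\\
A(t)\le C\big(U(t)-U(t-1)\big)^{1/3}+C\eps^6,\label{third}\\
U_t\ge(1-\eta)\Delta_\eps U+(1-\eps^2)U-CU^{4/3}-\lambda_* .\label{KPP}
\end{gather}
Up to additive errors $O(\eps^6)$, the functions $A,I,U$ are Lipschitz in space and $\frac12$-H\"older in time on this set, with constants independent of $K$.
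\begin{proof}
Put $\lambda(y)=K^{-1}\max_{|y'-y|\le\eps}\Lambda_{y'}$, and let $\tilde A=\Delta_\eps U+U-D$ and $\tilde I=rU+D$. Counting the particles at a site gives
\begin{equation}\label{errors}
\begin{aligned}
|A-\tilde A|&\le\eta\,\big(\Delta_\eps U+4d\eps^{-2}U+U+D\big)+C\lambda,\\
|I-\tilde I|&\le\eta\,(rU+D)+C\lambda .
\end{aligned}
\end{equation}

\noindent\textbf{Step 1: the occupation time.}
The clock $\Pi^2$ alone gives $I\ge\frac r2U-\lambda$. Hence $D\ge\frac r4U^2-\lambda U$. Since $A\ge0$, \eqref{errors} yields at every time
\begin{equation}\label{ell}
0\le(1+\eta)\Delta_\eps U+(2+\lambda)U-\tfrac r8U^2+C\lambda .
\end{equation}
For an arbitrary point $x_0$, let
\[
\bar U(y)=C_*\big(1+K^{-1}\Theta(x_0)(1+|y-x_0|^2)^d\big).
\]
Then $\Delta_\eps\bar U\le C\bar U$ and $\lambda\le C\bar U/C_*$. As $U(t,\cdot)$ has finite support, there is a smallest $C_*$ with $U(t,\cdot)\le\bar U$. At a contact point, \eqref{ell} and $\bar U\ge C_*$ show that $C_*\le C$. Going back to \eqref{errors}, we find $A+D+I\le C\eps^{-2}\bar U$. This proves the first claim.

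From now on $x_0$ is regular. On $B(x_0,3L^6)$ we then have $U\le C$, $A+D+I\le C\eps^{-2}$ and $C\lambda\le\lambda_*$. So \eqref{errors} gives \eqref{approx}.

\smallskip
\noindent\textbf{Step 2: the densities.}
The function $\tilde A$ is continuous and piecewise linear in time, it vanishes at $t=0$, and
\[
\tilde A_t=\Delta_\eps\tilde A+A(1-\rho)+O(\eps^4)\le\Delta_\eps\tilde A+\tilde A(1-\tilde A)+C\eps^4 .
\]
For a site $y^0\in B(x_0,2L^6)$, the function $1+\eps+\eps\sum_j\cosh((y_j-y^0_j)/2)$ is a strict supersolution. On the boundary of $B(y^0,L^2)$ it exceeds $C\eps^{-2}$. Hence $A\le1+C\eps$ at $y^0$. Next, $\partial_t\big(e^{-U}(r+\tilde I)\big)=e^{-U}A\,(A+O(\eps^6))$, so that
\begin{equation}\label{Iform}
r+I=e^{U}\Big(r+\int_0^te^{-U}A^2\,ds\Big)+O(\eps^6).
\end{equation}
This completes \eqref{bounds}, on $B(x_0,2L^6)$.

\smallskip
\noindent\textbf{Step 3: regularity.}
For $f=\tilde A$ and $f=U$, both $f$ and $f_t-\Delta_\eps f$ are bounded on $B(x_0,2L^6)$. By Step 1, they are bounded everywhere by a fixed power of $\eps^{-1}+|y-x_0|$. The discrete gradient of the lattice heat kernel has $\ell^1$-norm at most $Ct^{-1/2}$. Duhamel's formula over a unit time interval therefore shows that $f$ is Lipschitz in space and $\frac12$-H\"older in time on $B(x_0,L^6)$. The same follows for $I$ from \eqref{Iform} and $\int A\,ds\le C$, up to $O(\eps^6)$.

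For $u\le1$ we now have $U(t)-U(t-1)\ge u\,(A(t)-C\sqrt u-C\eps^6)$. Choosing $\sqrt u=cA(t)$ gives \eqref{third}. In particular,
\begin{equation}\label{rhoU}
\rho\le CU^{1/3}+C\eps^6 .
\end{equation}
As $U$ is nondecreasing in time, $D\le CU^{4/3}+C\eps^6U$. We insert this into \eqref{errors} and obtain \eqref{KPP}, because $U_t=A$.
\end{proof}
\end{proposition}

\section{Spreading near a regular point}\label{s:local}

\textbf{Assumption}: In this section $x_0$ is regular, and $x,y\in B(x_0,2L^5)$. The parameter $\gamma\in(0,1/10)$ is fixed.

\medskip
For a vector $\xi$ with $|\xi|\in\{0,1\}$, let $X^\xi$ be the random walk that makes each nearest-neighbor step $j$ at rate $(1-\eta)\eps^{-2}e^{-\xi\cdot j}$. Its drift is $-2\xi+O(\eps^2)$. The process $X^\xi_u-X^\xi_0+2u\xi$ converges to $\BM$ as $K\to\infty$, uniformly in $\xi$. Since $\eps L\to0$, this remains true after rescaling space by $L$ and time by $L^2$.

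\begin{lemma}\label{FK}
Put $z(s,y')=\xi\cdot(y'-x)-(1+|\xi|^2)s$. Let $\mathcal D\subset[0,\infty)\times B(x_0,L^6/2)$ be a region in which $-z_-\le z\le z_+$. Assume that $e^{z(0,\cdot)}U(t,\cdot)\ge\kappa$ on a set $F$. Then, for $(s,y')\in\mathcal D$,
\[
e^{z(s,y')}U(t+s,y')\ge\kappa e^{-\omega s}p-s\lambda_*e^{z_+},\qquad \omega=C\eps^2+C(\kappa e^{z_-})^{1/3}.
\]
Here $p$ is the probability that $X^\xi$, started at $y'$, satisfies $X^\xi_s\in F$ and $(s-u,X^\xi_u)\in\mathcal D$ for all $u\le s$.
\begin{proof}
Let $\mathcal L$ be the generator of $X^\xi$ and $V(s,\cdot)=e^{z}U(t+s,\cdot)$. At points of $\mathcal D$ where $V\le\kappa$, we have $U\le\kappa e^{z_-}$, and \eqref{KPP} gives $V_s\ge\mathcal LV-\omega V-\lambda_*e^{z_+}$. Therefore $\min\{V,\kappa\}$ satisfies this inequality in all of $\mathcal D$, for almost every $s$. It is non-negative everywhere. We apply Dynkin's formula up to the exit from $\mathcal D$.
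\end{proof}
\end{lemma}

\begin{lemma}\label{growth}
There are $s_0\ge1$ and $\delta\in(0,1/4)$, depending only on $d$ and $r$, with the following property. If $U(t,x)\ge u$ and $K^{-1+\gamma}\le u\le\delta$, then for all integers $0\le n\le 5L^5$,
\[
U(t+1+ns_0,\cdot)\ge\min\{2^nc\,\eps^du,\ 2\delta\}\qquad\text{on }B(x,n+1).
\]
If $u$ does not depend on $K$, the factor $\eps^d$ can be replaced by $u^d$.
\begin{proof}
We use Lemma \ref{FK} with $\xi=0$ and $\mathcal D=[0,s]\times B(x,L)$. For $s=1$ and $F$ a single site, the local limit theorem gives $p\ge c\eps^d$ on $B(x,1)$. This is the case $n=0$. For fixed $u$, Lipschitz continuity gives $U\ge u/2$ on $F=B(x,cu)$, and then $p\ge cu^d$.

Now assume that $U(t',\cdot)\ge u'$ on some ball $F=B(x',1)$, where $C\lambda_*\le u'\le2\delta$. For $s=s_0$ and starting points in $B(x',2)$, we have $p\ge cs_0^{-d/2}$. Choose $s_0$ such that $cs_0^{-d/2}e^{s_0/2}\ge3$, and then $\delta$ so small that $\omega\le1/2$. Lemma \ref{FK} gives $U(t'+s_0,\cdot)\ge3u'-C\lambda_*\ge2u'$ on $B(x',2)$. The claim follows by induction.
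\end{proof}
\end{lemma}

We define the \textit{arrival time}
\[
\tau(x)=\inf\{t:U(t,x)\ge\delta\}\in(0,\infty].
\]
Put $c_0=\min\{r\delta/3,1\}$. By \eqref{bounds} and Lemma \ref{growth},
\begin{equation}\label{crude}
I(t,x)\ge c_0\ \text{ for }t\ge\tau(x),\qquad \tau(y)\le\tau(x)+C(1+|y-x|).
\end{equation}
We need three sharper versions of the second bound.

\begin{proposition}\label{spread}
Let $\ell\ge2$, $\mu>\pi^2$ and $\theta\in(0,1)$ be fixed.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $|y-x|\le\ell$, then $\tau(y)\le\tau(x)+\frac12|y-x|+C_1\log\ell$.
\item It holds that $\tau(y)\le\tau(x)+|y-x|/(2-\mu L^{-2})+C_\mu L^2$.
\item If $U(t,x)\ge K^{-1+\gamma}$ and $\theta L^2\le|y-x|\le L^2/\theta$, then
\[
\tau(y)\le t+\tfrac12|y-x|+(\tfrac12+C\gamma)L .
\]
\end{enumerate}
\begin{proof}
We use Lemma \ref{FK} with $\xi=e=(y-x)/|y-x|$. In the coordinate $Z=y'-x-2se$, for which $z=e\cdot Z$, the walk is asymptotically a Brownian motion without drift.

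(a) By \eqref{crude}, we may assume that $s=|y-x|/2\ge1$. At time $t=\tau(x)+C$ we have $U\ge2\delta$ on $F=B(x,1)$. Take $\kappa=\delta\ell^{-3}$ and $\mathcal D=\{z>-4,\ |Z|<\sqrt L\}$. Then $\omega s\le C$, and the term containing $\lambda_*$ tends to zero. The reflection principle gives $p\ge c\ell^{-1-d/2}$ for large $K$. Hence $U(t+s,y)\ge c\ell^{-4-d/2}$. Lemma \ref{growth} raises this value to $\delta$ within time $C\log\ell$.

For the other two parts, put $\kappa=K^{-1+3\gamma}$. We call $(t',x')$ a \textit{seed} if
\[
e^{e\cdot(y'-x')}U(t',y')\ge\kappa\qquad\text{for all }y'\in B(x',\gamma L/2).
\]
If $U(t,x)\ge K^{-1+\gamma}$, then $(t+C\gamma L,x)$ is a seed by Lemma \ref{growth}. We apply Lemma \ref{FK} at a seed, with $F$ its ball and
\[
\mathcal D=\{-(1-4\gamma)L<z<\gamma L,\ |Z|<L^{3/2}\}.
\]
For $s=O(L^2)$, we have $\omega s\to0$ and $s\lambda_*e^{\gamma L}=o(\kappa)$. Hence
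\begin{equation}\label{seed}
e^zU\ge\kappa\,(p-o(1)).
\end{equation}

(b) Choose $\gamma$ such that $\pi^2/(1-3\gamma)^2<\mu$. Start $\BM$ anywhere in $B(0,0.6\gamma)$. The probability that it stays in the slab $\{-1+4\gamma<z<\gamma\}$ up to time $M\geq1$ and ends in $B(0,\gamma/2)$ is at least
\[
c_\gamma M^{-(d-1)/2}\exp\big(-\pi^2M/(1-3\gamma)^2\big).
\]
Fix $M$ so large that this exceeds $2e^{-\mu M}$. By \eqref{seed}, if $(t',x')$ is a seed, then so is $(t'+ML^2,\ x'+(2ML^2-\mu M)e)$. We start at the seed $(\tau(x)+C\gamma L,x)$ and iterate until the center is within distance $2ML^2$ of $y$. Lemma \ref{growth} then reaches $y$ within time $CML^2$.

(c) Choose $s$ such that $|y-x|=2s-(1-5\gamma)L$. Then $y$ corresponds to $Z=-(1-5\gamma)Le$, and $p\ge c_{\gamma,\theta}$. By \eqref{seed}, $U(t+C\gamma L+s,y)\ge c_{\gamma,\theta}K^{-2\gamma}$. Lemma \ref{growth} raises this value to $\delta$ within time $C\gamma L$.
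\end{proof}
\end{proposition}

\section{Growing around the irregular regions}\label{s:perc}

We tile $\R^d$ by the boxes $L^4(k+[-\frac12,\frac12)^d)$, which we identify with their indices $k\in\Z^d$. Let $\bar\Lambda_j$ be the maximum of $\Lambda$ over box $j$. We say that $j$ \textit{spoils} $k$ if $\bar\Lambda_j>\eta^{-2}(1+|j-k|_\infty)^d$. A box is \textit{bad} if some box spoils it, and \textit{good} otherwise. Every point in the closure of a good box is regular. Two boxes are $*$-adjacent if their closures meet.

\begin{lemma}\label{peierls}
Let $\Omega_K$ be the event that every finite $*$-connected set $S$ of boxes with $0\in S$ contains at most $L^{-3}|S|$ bad boxes. Then $\P(\Omega_K)\to1$.
\begin{proof}
By \eqref{tail} and $1/\eta\ge L^8$, a box spoils some box at distance $n$ with probability at most $\exp(-L^7(1+n)^d)$. Fix $S$, and let $N_j$ be the number of boxes of $S$ spoiled by $j$. These variables are independent, and
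\[
\E e^{L^4N_j}\le1+\sum_{n\ge\operatorname{dist}(j,S)}\exp\big(L^4(2n+1)^d-L^7(1+n)^d\big).
\]
At most $(2n+1)^d|S|$ boxes lie within distance $n$ of $S$. Therefore $\prod_j\E e^{L^4N_j}\le e^{|S|}$, and $S$ violates the condition with probability at most $e^{-(L-1)|S|}$. There are at most $C^n$ sets $S$ of size $n$.
\end{proof}
\end{lemma}

We use the following theorem of Kesten, see \cite{Tim}. Let $\mathcal C\subset\Z^d$ be finite and $*$-connected, with $d\ge2$. Consider the vertices outside $\mathcal C$ that are $*$-adjacent to $\mathcal C$ and can be joined to infinity by a nearest-neighbor path avoiding $\mathcal C$. They form a nearest-neighbor connected set $\partial\mathcal C$.

\begin{lemma}\label{rays}
Let $d\ge2$. On $\Omega_K$, for every unit vector $e$ there are disjoint intervals $(\alpha_j,\beta_j)\subset(0,\infty)$, called \textit{gaps}, and numbers $g_j\ge L^4$ with the following properties. The point $se$ is regular whenever $s\ge0$ lies in no gap, and for all $R>0$,
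\[
\beta_j-\alpha_j\le g_j,\qquad\tau(\beta_je)\le\tau(\alpha_je)+g_j,\qquad\sum_{\alpha_j\le R}g_j\le CL^{-3}R .
\]
In particular, at most $CL^{-7}R$ gaps meet $[0,R]$.
\begin{proof}
On $\Omega_K$, box $0$ is good and all $*$-connected clusters of bad boxes are finite. No cluster $\mathcal C$ separates $0$ from infinity. Indeed, such a cluster would meet the positive and the negative first axis. It could then be joined to $0$ by adding at most $|\mathcal C|$ boxes, in contradiction to $\Omega_K$.

Put $\beta_0=0$. Let $\alpha_j$ be the first $s>\beta_{j-1}$ at which $se$ lies in the closure of a bad box, and let $\mathcal C_j$ be the cluster of this box. Let $\beta_j$ be the last $s$ at which $se$ lies in the closure of $\mathcal C_j$. The closures of different clusters are disjoint, so $\alpha_j>\beta_{j-1}$, and the $\mathcal C_j$ are distinct. Each $\partial\mathcal C_j$ consists of at most $3^d|\mathcal C_j|$ boxes, all of them good.

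By induction, the boxes traversed between $\beta_{j-1}$ and $\alpha_j$ are joined to $0$ by nearest-neighbor paths of good boxes. They are therefore joined to infinity outside $\mathcal C_j$. Those traversed after $\beta_j$ are joined to infinity along the ray. Hence $\alpha_je$ and $\beta_je$ both lie in the closure of $\partial\mathcal C_j$, which also continues the induction. Applying \eqref{crude} along $\partial\mathcal C_j$ gives the first two bounds, with $g_j=CL^4|\mathcal C_j|$.

If $\alpha_1\le R$, the segment $[0,Re]$ meets the closures of at most $CR/L^4$ boxes. Together with the clusters $\mathcal C_j$ with $\alpha_j\le R$, these form a $*$-connected set containing $0$. On $\Omega_K$, this implies $\sum_{\alpha_j\le R}|\mathcal C_j|\le CL^{-3}R/L^4$.
\end{proof}
\end{lemma}

\section{Survival and speed}\label{s:speed}

\subsection{The genealogy}

We need a second construction of the process. In the \textit{free tree}, particles jump and split at the same rates as before, but never become inactive. Each carries a Poisson process of marks $(t,u)\in(0,\infty)^2$ of unit intensity, and we call $u$ the height of the mark. An active particle at $x$ becomes inactive at its first mark with $u\le\rho(t-,x)-1/K$. From then on, its descendants in the free tree are ignored. Inactive particles are also produced at rate $r$, as before. This gives a process $(A,I)$ with the same law as in Section \ref{s:noise}. By gluing the two constructions along $(A,I)$, we may assume that they live on one probability space.

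A subtree founded at $(s,x)$ is \textit{fertile} if two conditions hold during $[s,s+4\gamma L]$. First, all its particles stay in $B(x,12\gamma L)$. Second, after pruning it at all marks of height at most $1/L$, the remaining particles have a total lifetime of at least $K^{2\gamma}$. A subtree is fertile with probability $1-o(1)$. For the first condition, this is the first moment bound for a branching random walk with speed $2+o(1)$. For the second, note that the pruned tree is a birth and death process with rates $1$ and $1/L$.

\begin{lemma}\label{fertile}
Assume that an active particle founds a fertile subtree at $(s,x)$, and that $x$ is within distance $L^5$ of a regular point. Then $U(s+4\gamma L,x')\ge K^{-1+\gamma}$ for some $x'\in B(x,12\gamma L)$.
\begin{proof}
If a particle of the pruned tree becomes inactive during $[s,s+4\gamma L]$, then $\rho>1/L$ at its site. By \eqref{rhoU}, $U\ge cL^{-3}$ there. Otherwise, the values of $KU$ at the $K^{o(1)}$ sites of the ball add up to at least $K^{2\gamma}$.
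\end{proof}
\end{lemma}

We apply this to the initial particle, with $\gamma=1/20$. Together with Lemmas \ref{growth} and \ref{peierls}, it shows that
\begin{equation}\label{start}
\Omega'_K=\Omega_K\cap\{\tau(0)<\infty\}\qquad\text{satisfies}\qquad\P(\Omega'_K)\to1 .
\end{equation}

\subsection{The lower bound}

\begin{proposition}\label{lower}
Let $d\ge2$. On $\Omega'_K$, part \textup{(i)} and the lower bound in part \textup{(iv)} of Theorem \ref{main} hold.
\begin{proof}
Fix $\mu=\pi^2+\sigma/2$, and let $s$ lie outside the gaps of the ray with direction $e$. We cut the part of $[0,s]$ outside the gaps into at most $1+CL^{-5}s$ intervals of length at most $L^5$. We use Proposition \ref{spread}(b) on these intervals and Lemma \ref{rays} on the gaps. This yields
\[
\tau(se)\le\tau(0)+\frac s{2-\mu L^{-2}}+C_\mu(L^2+L^{-3}s).
\]
The gaps cover a fraction of at most $CL^{-3}$ of $[0,s]$. So the lower bound in (iv) follows from \eqref{crude}. In particular, infinitely many sites are visited, which implies (i).
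\end{proof}
\end{proposition}

\subsection{The upper bound}

A line of descent cannot fall back by much more than $L$ relative to speed $2$: it would then run into the tissue built by its own offspring. We show that avoiding this costs a factor $\exp(-\pi^2/L^2)$ per unit of time, to leading order in the exponent.

\begin{proposition}\label{upper}
Almost surely on $\Omega_K$, the upper bound in part \textup{(iv)} of Theorem \ref{main} holds.
\begin{proof}
Fix $\mu=\pi^2-\sigma/2$ and a unit vector $e$. The constants $\gamma$, $M$ and $\theta$ will be chosen in this order, and $K$ is chosen last. We cut time into blocks of length $T=ML^2$. For a line of descent $X$ in the free tree, put $Y_t=e\cdot X_t-2t$. We call a line up to time $nT$ \textit{fast} if $Y_{nT}\ge-\mu Mn$.

We use the many-to-one formula \cite{HR}, followed by an exponential change of measure. The expected number of lines up to time $nT$ with a property $F$ is at most
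\begin{equation}\label{m21}
e^{n}\,\hat\E\big[e^{-Y_{nT}};F\big].
\end{equation}
Under $\hat\P$, the line makes each nearest-neighbor step $j$ at rate $\eps^{-2}e^{e\cdot j}$. Independently, it carries marks and founds independent subtrees at rate $2$. The factor $e^n$ absorbs the lattice error $\exp(O(\eps^2nT))$. Under $\hat\P$, the process $(X_{L^2t}-2L^2te)/L$ converges to $\BM$, with bounded exponential moments.

\smallskip
\noindent\textbf{Step 1: fast lines rarely meet bad boxes.}
Let $w_j$ be the supremum of $|X_t-X_{jT}-2(t-jT)e|$ over the block $[jT,(j+1)T]$. Then $\hat\E e^{w_j/L}\le C_M$. By \eqref{m21}, the expected number of fast lines with $\sum_{j<n}w_j>nTL^{-1/2}$ is at most $(C_Me^{\mu M+1-M\sqrt L})^n$. So almost surely there is none for large $n$.

Consider any other fast line. Call $j\in\{1,\dots,n\}$ a record if $e\cdot X_{jT}$ exceeds all earlier values $e\cdot X_{j'T}$ by at least $T$. The running maximum of these values increases by at most $2T+w_{j-1}$ at a record, and by at most $T$ otherwise. In total it increases by at least $2nT-\sum w_j$. Hence at most $2nL^{-1/2}$ indices are not records.

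The polygon through the points $X_{jT}$ meets at most $C_Mn$ boxes. On $\Omega_K$, at most $C_MnL^{-3}$ of them are bad. Each box contains at most $CL^2$ record positions. So for large $n$, at most $n_0=3nL^{-1/2}$ of the blocks start at a point that is not regular.

\smallskip
\noindent\textbf{Step 2: fatal blocks.}
Put $q=1+C_2\gamma$. We call the block $[jT,(j+1)T]$ \textit{fatal} if it contains times $s<t$ such that the line founds a fertile subtree at time $s$, has a mark of height at most $c_0$ at time $t$, and
\[
|X_s-X_{jT}|\le3T,\qquad\theta L^2\le|X_t-X_s|\le2(t-s)-qL .
\]
Assume that $X_{jT}$ is regular and that the line is active up to time $t$. For a suitable $C_2=C_2(d,r)$, Lemma \ref{fertile} and Proposition \ref{spread}(c) give $\tau(X_t)<t$. By \eqref{crude}, the mark at time $t$ then inactivates the line. In view of Step 1, for large $n$ a fast line that is still active has at most $n_0$ fatal blocks.

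\smallskip
\noindent\textbf{Step 3: the cost of a block that is not fatal.}
Choose $\gamma$, $q'>q$ and $k>\sqrt\mu$ such that $kq'<\pi$, and put $\beta=k/\sin(kq')$. Let $\BM$ be one-dimensional, with running maximum $\bar\BM$. By It\^o's formula,
\[
\exp(k^2t-\beta\bar\BM_t)\,\sin\big(k(q'-\bar\BM_t+\BM_t)\big)
\]
is a non-negative supermartingale until $\bar\BM-\BM$ reaches $q'$. Consequently,
\begin{equation}\label{draw}
\E\big[e^{-\beta\BM_M};\ \bar\BM-\BM\le q\text{ on }[0,M]\big]\le C_{k,q,q'}\,e^{-k^2M}\le e^{-\mu M-5},
\end{equation}
where the last inequality fixes $M$.

Under $\hat\P$, the fertile subtrees and the marks of height at most $c_0$ arrive as Poisson processes whose rates are bounded below. They become dense on the time scale $L^2$. For $t-s\ge\theta L^2$, the transverse displacement changes $|X_t-X_s|$ only by a term that is bounded in probability. Hence
\[
\limsup_{K\to\infty}\hat\E\big[e^{-\beta Y_T/L};\ [0,T]\text{ not fatal}\big]\le\E\big[e^{-\beta\BM_M};\ \BM_t-\BM_s\ge-q\text{ if }\theta<t-s,\ t\le M\big],
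\]
uniformly in $e$. As $\theta\to0$, the right side decreases to the left side of \eqref{draw}. For small $\theta$ and large $K$, the expectation on the left is therefore at most $e^{-\mu M-4}$. Without the restriction, it is at most some $C_{M,\beta}\geq1$.

\smallskip
\noindent\textbf{Step 4: conclusion.}
A fast line satisfies $e^{-Y_{nT}}\le e^{\mu Mn}e^{-\beta Y_{nT}/L}$, and the blocks are independent under $\hat\P$. By \eqref{m21}, the expected number of fast lines with at most $n_0$ fatal blocks is bounded by
\[
e^{(\mu M+1)n}\,2^n\,e^{-(\mu M+4)(n-n_0)}\,C_{M,\beta}^{\,n_0}\le e^{-n}.
\]
So almost surely on $\Omega_K$, no active line is fast for large $n$. We apply this to a finite $L^{-2}$-net of directions $e$. At time $nT$, all active particles then lie within distance $(2-\mu L^{-2}+CL^{-4})nT$ of the origin.

Finally, the expected number of free particles that move farther than $n/\sqrt{\log n}$ during $[nT,(n+1)T]$ is at most $\exp(C_Kn-c_Kn\sqrt{\log n})$, by the Poisson tail of the number of jumps. This is summable, so the bound extends to all large times.
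\end{proof}
\end{proposition}

\section{Concluding the proof of the main result}\label{s:end}

We first show that a regular point is organized unless the tissue arrives too early ahead of it.

\begin{proposition}\label{compact}
For all $\sigma>0$ and $k_0\in\mathbb N$, there are $k_1$ and $K_0$ such that the following holds for $K\ge K_0$. Let $x\ne0$ be regular with $\tau(x)<\infty$, and put $e=x/|x|$. If
\begin{equation}\label{straight}
\tau(x+\ell e)\ge\tau(x)+\ell/2-\log^3\ell\qquad\text{for }\ell=2^{k_0},2^{k_0+1},\dots,2^{k_1},
\end{equation}
then $x$ is $\sigma$-organized.
\begin{proof}
Otherwise there is a sequence of counterexamples with $K\to\infty$ and $k_1\to\infty$, and we may assume that $e$ converges.

\smallskip
\noindent\textbf{Step 1: bounded times.}
By Proposition \ref{apriori}, a subsequence of $(A,I,U)(\tau(x)+t,x+y)$ converges locally uniformly to a limit $(A^*,I^*,U^*)$. Differentiating \eqref{approx} in time shows that $(A^*,I^*)$ solves \eqref{PDE} in the sense of distributions. By its H\"older continuity, it is a classical solution. Moreover, $U^*_t=A^*$, $U^*(0,0)=\delta$, $0\le A^*\le1$, $U^*\le C$ and $A^*+I^*\le C(U^*)^{1/3}$.

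Fix $y$, and choose a power $\ell$ of two that lies between $2^{k_0}+4|y|^2$ and twice this number. Then $|\ell e-y|\le\ell-e\cdot y+1$. By \eqref{straight} and Proposition \ref{spread}(a), eventually
\[
\tau(x+y)\ge\tau(x+\ell e)-\tfrac12|\ell e-y|-C\log\ell\ge\tau(x)+\tfrac12e\cdot y-C_{k_0}\log^3(2+|y|).
\]
By Lemma \ref{growth}, if $U(t',x+y)\ge u$ for a fixed $u\le\delta$, then $\tau(x+y)\le t'+C\log(1/u)$. These two facts give the bound \eqref{ahead} for $U^*$, and hence for $A^*+I^*$. In particular $U^*(-\infty,0)=0$, so $A^*$ does not vanish identically. Thus $A^*>0$ by the strong maximum principle. Theorem \ref{rigid} shows that the limit is a translate of the critical wave, and this determines our choice of $t_x$.

\smallskip
\noindent\textbf{Step 2: all times.}
Let $\sigma'$ be small, and choose first $\ell$ and then $S$ large. Put $t_\pm=\tau(x)\pm S$. By Step 1, far enough along the sequence we have on $B(x,\ell)$
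\[
U(t_-)\le\sigma',\qquad A(t_+)\le\sigma',\qquad|I(t_+)-2|\le\sigma' .
\]
For $t\le t_-$, \eqref{rhoU} and the monotonicity of $U$ give $\rho\le C\sigma'^{1/3}$.

For $t\ge t_+$, put $V=U(t)-U(t_+)$. Since $I$ is nondecreasing in time, $D(t)-D(t_+)\ge\frac32V$ on $B(x,\ell)$. Subtracting \eqref{approx} at the times $t$ and $t_+$ yields
\[
0\le A(t)\le\Delta_\eps V-\tfrac12V+2\sigma' .
\]
As $V\le C$, we can compare $V$ with $4\sigma'+Ce^{-c\ell}\sum_j\cosh((y_j-x_j)/2)$. This gives $V\le5\sigma'$ on $B(x,1+1/\sigma)$, for all $t\ge t_+$. On this ball, \eqref{approx} and \eqref{bounds} imply $I(t)-I(t_+)\le C\sigma'$, and \eqref{third} implies $A(t)\le C\sigma'^{1/3}$ for $t\ge t_++1$.

The wave is equally close to its limits at these early and late times. On $[t_-,t_++1]$, Step 1 applies. For small $\sigma'$, the point $x$ is therefore $\sigma$-organized, a contradiction.
\end{proof}
\end{proposition}

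\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
We work on the event $\Omega'_K$ from \eqref{start}. Parts (i) and (iv) are Propositions \ref{lower} and \ref{upper}.

\smallskip
\noindent\textbf{Part (iii).}
Fix a ray with direction $e$, and put $f(s)=\tau(se)$. All bounds below are uniform in $e$. By Proposition \ref{upper}, $f(R)\ge R/2$ for large $R$. We may assume that $R$ lies in no gap, since this can be achieved by increasing it by a factor of at most $1+CL^{-3}$.

Fix $\ell\ge2$, and let $S_\ell$ be the set of $s$ such that $[s,s+\ell]$ lies in $[0,R]$ and meets no gap. Removing the gaps from $[0,R]$ leaves at most $1+CL^{-7}R$ intervals $[p,q]$. For each of them, \eqref{crude} gives
\[
\int_{S_\ell\cap[p,q]}\big(f(s+\ell)-f(s)\big)\,ds\ge\ell\,\big(f(q)-f(p)\big)-C\ell^2 .
\]
By Lemma \ref{rays}, the increments $f(q)-f(p)$ add up to at least $f(R)-f(0)-CL^{-3}R$. For large $K$, and then large $R$, it follows that
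\[
\int_{S_\ell}\Big(\frac\ell2+C_1\log\ell-f(s+\ell)+f(s)\Big)\,ds\le(C_1\log\ell+1)R .
\]
The integrand is non-negative by Proposition \ref{spread}(a). By Markov's inequality, the set of $s\in S_\ell$ with $f(s+\ell)<f(s)+\ell/2-\log^3\ell$ has length at most $CR/\log^2\ell$. For $\ell=2^k$, these bounds are summable in $k$.

Choose $k_0$ such that their sum over $k\ge k_0$ is at most $\sigma R/4$, and take $k_1$ from Proposition \ref{compact}. For large $K$ and $R$, the complement of $S_{2^{k_1}}$ in $[0,R]$ has length at most $\sigma R/4$. At every remaining $s>0$, the point $se$ satisfies the assumptions of Proposition \ref{compact}. This proves (iii).

\smallskip
\noindent\textbf{Part (ii).}
We apply (iii) with a smaller parameter $\sigma'$. At a $\sigma'$-organized point, $|I(\infty,x)-2|\le\sigma'$. The other points fill a fraction of at most $d\sigma'$ of a large ball. At those that are regular, $I(\infty,x)\le C$. By Proposition \ref{apriori} and the ergodic theorem, the irregular points contribute at most
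\[
C\eps^{-2}\sup_x\E\big[1+\Theta(x);\ \Theta(x)>\eps^{-17}\big]
\]
to the limiting mean, almost surely. By \eqref{tail}, $\P(\Theta(x)>u)\le C\eps^{-d}e^{-\eta u/2}$ for $u\ge\eps^{-17}$. So this contribution tends to zero as $K\to\infty$, and (ii) follows.
\end{proof}

\section{Extinction in one dimension}\label{s:oned}

On the line, the tissue cannot grow around an obstacle. We show that obstacles exist.

\begin{proof}[\textbf{Proof of Theorem \ref{oned}}]
In this proof, constants may depend on $K$ and $\eps$. We define $\Lambda'_x$ and $\Theta'(x)$ as in Section \ref{s:noise}, with two changes. We take $\eta=1/2$, and a jump clock enters only through its upward deviation $\sup_u(\Pi(u)-\frac32u)$. Let $\lambda'$ be the corresponding version of $\lambda$. If we discard the outgoing jumps when counting the particles at a site, then \eqref{ell} is replaced by
\[
0\le C\sum_{|y'-y|\le\eps}U(t,y')+\lambda'U-\tfrac r8U^2+C\lambda' .
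\]
The barrier from Step 1 of the proof of Proposition \ref{apriori} still applies. It gives $U(\infty,x)\le C_3(1+\Theta'(x))$ at every site.

Choose $n$ with $\P(\Theta'(x)\le n)>0$, and put $u_0=K\eps^{-2}C_3(1+n)$. Deleting the points of $\Pi_{x\to x+\eps}$ in $[0,u_0]$ does not increase $\Theta'(x)$. Hence the event
\[
\{\Theta'(x)\le n,\ \Pi_{x\to x+\eps}(u_0)=0\}
\]
has positive probability. On this event, no particle ever jumps from $x$ to $x+\eps$. By ergodicity of the clocks, it almost surely occurs for some $x>0$. Its mirror image occurs for some $x<0$. The process is thus confined to finitely many sites, and $\int_0^\infty\sum_xKA(t,x)\,dt$ is finite. This is only possible if the active particles die out.
\end{proof}

\section{Discussion and outlook}

\subsection{What selects the density}

The value $2$ is not the equilibrium of a local balance. It is a property of the wave, and the wave is determined by its leading edge. The proof shows why the noise does not disturb this mechanism. Irregular regions are rare and can be bypassed. Lemma \ref{contr} then shows that the front forgets what has happened behind it, although the tissue never does. The noise is far more visible in the speed, which is set where only a few particles are present. In one dimension it eventually stops the growth, so there the traveling wave can describe only a transient.

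\subsection{What remains open}

Theorem \ref{main} concerns large $K$, in the range \eqref{regime}. It does not cover the off-lattice model simulated in \cite{Han}, where a single encounter stops a tip. We used $r>0$ in Sections \ref{s:rigid} and \ref{s:noise}. This is the case in which a moving tip leaves a duct behind, but the waves of \cite{K1} also exist for $r=0$. For fixed $K$, part (iv) bounds the speed from both sides without proving that it has a limit. Finally, Hannezo \textit{et al.}\ report unusually large fluctuations of the density around its mean. Part (ii) identifies the mean, and the fluctuations are the natural next question.

\begin{thebibliography}{99}\small

\bibitem{AHR} J. An, C. Henderson, L. Ryzhik. Pushed, pulled and pushmi-pullyu fronts of the Burgers-FKPP equation. arXiv:2108.07861.

\bibitem{AT} L. Arnold, M. Theodosopulu. Deterministic limit of the stochastic model of chemical reactions with diffusion. \textit{Adv. Appl. Probab.} 12 (1980), 367--379.

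\bibitem{Aro} D. G. Aronson. The asymptotic speed of propagation of a simple epidemic. In \textit{Nonlinear Diffusion}, Pitman, 1977, 1--23.

\bibitem{BRT} V. Bansaye, G. Raoul, M. Toma\v{s}evi\'c. Growing random planar network with oriented branching and fusion. arXiv:2604.19184.

\bibitem{BG} J. B\'erard, J.-B. Gou\'er\'e. Brunet-Derrida behavior of branching-selection particle systems on the line. \textit{Comm. Math. Phys.} 298 (2010), 323--342.

\bibitem{BD} \'E. Brunet, B. Derrida. Shift in the velocity of a front due to a cutoff. \textit{Phys. Rev. E} 56 (1997), 2597--2604.

\bibitem{CDR} R. Catellier, Y. D'Angelo, C. Ricci. A mean-field approach to self-interacting network, convergence and regularity. arXiv:2007.00353.

\bibitem{CD} J. T. Cox, R. Durrett. Limit theorems for the spread of epidemics and forest fires. \textit{Stochastic Process. Appl.} 30 (1988), 171--191.

\bibitem{EK} S. N. Ethier, T. G. Kurtz. \textit{Markov Processes: Characterization and Convergence}. Wiley, 1986.

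\bibitem{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre, L. Ryzhik. A short proof of the logarithmic Bramson correction in Fisher-KPP equations. \textit{Netw. Heterog. Media} 8 (2013), 275--289.

\bibitem{Han} E. Hannezo, C. L. G. J. Scheele, M. Moad, N. Drogo, R. Heer, R. V. Sampogna, J. van Rheenen, B. D. Simons. A unifying theory of branching morphogenesis. \textit{Cell} 171 (2017), 242--255.

\bibitem{HR} S. C. Harris, M. I. Roberts. The many-to-few lemma and multiple spines. \textit{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53 (2017), 226--242.

\bibitem{Hof} C. Hoffman. Geodesics in first passage percolation. \textit{Ann. Appl. Probab.} 18 (2008), 1944--1969.

\bibitem{K1} F. Kreten. Traveling waves of an FKPP-type model for self-organized growth. \textit{J. Math. Biol.} 84 (2022), 42. arXiv:2107.06740.

\bibitem{K2} F. Kreten. Convective stability of the critical waves of an FKPP growth process. arXiv:2305.10228.

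\bibitem{Kuw} L. Kuwata. A generalised spatial branching process with ancestral branching to model the growth of a filamentous fungus. arXiv:2409.13627.

\bibitem{LPZ} S. P. Lalley, E. A. Perkins, X. Zheng. A phase transition for measure-valued SIR epidemic processes. \textit{Ann. Probab.} 42 (2014), 237--310.

\bibitem{Lie} G. M. Lieberman. \textit{Second Order Parabolic Differential Equations}. World Scientific, 1996.

\bibitem{MMQ} C. Mueller, L. Mytnik, J. Quastel. Effect of noise on front propagation in reaction-diffusion equations of KPP type. \textit{Invent. Math.} 184 (2011), 405--453.

\bibitem{Tim} \'A. Tim\'ar. Boundary-connectivity via graph theory. \textit{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\bibitem{ZZ} X. Zheng, Q. Zhu. Supercritical spatial SIR epidemics: spreading speed and herd immunity. arXiv:2111.15092.

\end{thebibliography}

\end{document}
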